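\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\D{\mathbb D}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\X{\mathcal X}
\def\A{\mathcal A}
\def\s{\sigma}
\def\l{\lambda}
\def\vare{\varepsilon}
\def\sa#1{\|#1\|_{\rm SA}}
\def\ip#1#2{\langle #1,#2\rangle}

\title{The logarithms in von Neumann's inequality on the polydisk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $d$ commuting contractions, von Neumann's inequality is known to hold
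up to a factor of order $\log n_3\cdots\log n_d$, where $n_j$ is the degree
of the polynomial in the $j$th variable. We prove that for every $d\ge3$
this is sharp, up to iterated logarithms. The construction also shows that
for three contractions and total degree $n$ the constant is at least
$(\log n)^{1/2-o(1)}$, and that the tridisk has an interpolating sequence
for $H^\infty$ that is not interpolating for the Schur--Agler algebra.
\end{abstract}

\section{Introduction}

In \cite{ando}, And\^o extended von Neumann's inequality \cite{vn} to pairs:
if $T$ is a pair of commuting contractions and $p$ is a polynomial, then
$\|p(T)\|\le\|p\|_\infty$, the supremum norm on the polydisk. For three
contractions this is false \cite{var,cd}, and the recent preprint \cite{tri}
announces that it stays false if a constant factor is allowed. So one wants
to know how large the factor must be. Let
\[
\sa{F}\ =\ \sup\{\|F(T)\| : T \text{ is a $d$-tuple of commuting strict
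contractions}\}
\]
denote the Schur--Agler norm of a holomorphic function $F$ on $\D^d$. The best
known upper bound for polynomials is due to Hartz \cite{hartz}, who built on
work of Daher and Pisier \cite[Chapter 4]{pisier}. It charges nothing for the
first two variables, and one logarithm for each of the others. We shall show
that every one of these logarithms is needed.

Let us first recall where they come from.

\begin{example}\label{exa}
Let $V$ be a contraction that commutes with $A_0,\dots,A_n$. By
\cite[Theorem 2.8]{hartz},
\begin{equation}\label{eqhartz}
\Big\|\sum_{k=0}^nA_kV^k\Big\|\ \le\
\Big(\frac1\pi\log(n+1)+2\Big)\sup_{z\in\D}\Big\|\sum_{k=0}^nA_kz^k\Big\| .
\end{equation}
If $p=\sum_{k\le n}p_k(z_1,z_2)z_3^k$, take $V=T_3$ and $A_k=p_k(T_1,T_2)$. By
And\^o's theorem the supremum in \eqref{eqhartz} is at most $\|p\|_\infty$, so
$\sa p=O(\log n)\|p\|_\infty$. Each further variable is handled by one more use
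of \eqref{eqhartz}.

The logarithm in \eqref{eqhartz} is sharp, as Foguel--Hankel operators show.
This does not settle the scalar problem, where the coefficients must be
polynomials in just two contractions. Indeed, it is proved in \cite{hartz} that
the Foguel--Hankel examples satisfy von Neumann's inequality up to a constant.
\end{example}

\subsection{Main results}

Let $\mathsf C(n_3,\dots,n_d)$ be the supremum of $\sa p/\|p\|_\infty$ over all
non-zero polynomials in $d$ variables that have degree at most $n_j$ in $z_j$
for $3\le j\le d$.

\begin{theorem}\label{thma}
For each $d\ge3$ there are positive constants $c_d$ and $C_d$ such that, for all
$n_3,\dots,n_d\ge16$,
\[
c_d\prod_{j=3}^d\frac{\log n_j}{\log\log n_j}\ \le\ \mathsf C(n_3,\dots,n_d)
\ \le\ C_d\prod_{j=3}^d\log n_j .
\]
In particular, $\mathsf C(n,\dots,n)=(\log n)^{d-2+o(1)}$.
\end{theorem}

The upper bound is Example~\ref{exa}, and the lower bound is what we have to
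prove. Our polynomials have high degree in $z_1$ and $z_2$. If the total degree
is restricted, we do not determine the exponent, but in three variables we get
half of the exponent in the upper bound.

\begin{theorem}\label{thmb}
There is $c>0$ such that for every $n\ge16$ some non-zero polynomial $p$ in three
variables, of total degree at most $n$, satisfies
\[
\sa p\ \ge\ c\Big(\frac{\log n}{\log\log n}\Big)^{1/2}\|p\|_\infty .
\]
\end{theorem}

Agler and McCarthy \cite{amint} characterized the interpolating sequences for
$H^\infty(\D^2)$ by uniform bounds on Gram matrices, using the equality of the
two norms on the bidisk. Our third theorem implies that their condition is not
necessary on the tridisk; see Remark~\ref{remgram}.

\begin{theorem}\label{thmc}
There is a sequence in $\D^3$ on which every bounded function extends to a
function in $H^\infty(\D^3)$, but on which some bounded function has no
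extension of finite Schur--Agler norm.
\end{theorem}

\subsection{Method and earlier work}

Our operators are block triangular, with shifts on the diagonal. In this they
resemble Foguel--Hankel operators (see \cite{pisier}) and the finite dimensional
examples of \cite{var,cd,dixon}. Hartz and Wang \cite{hw} have interpreted those
examples as the result of joining a Hardy space norm to a Hankel norm at a fixed
total degree, and have shown that the lower bounds so obtained stay bounded for
fixed $d$. We make the joins along a different surface for each of many scales,
namely where two of three exponents have become large.

In Section~\ref{secb} we give a condition for a perturbed shift to become
contractive under a bounded change of weights. Section~\ref{secc} supplies
trigonometric polynomials that are highly concentrated, and yet cheap to attach
to a shift. Section~\ref{secd} contains the main construction, which adds one
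variable to an example. Theorems~\ref{thma} and \ref{thmb} are deduced in
Section~\ref{sece}, and Theorem~\ref{thmc} in Section~\ref{secf}. No result of
\cite{tri} is used.

Throughout, $\N=\{0,1,2,\dots\}$, and $\vare_j$ is the $j$th unit vector of $\Z^d$.
The letters $c$ and $C$ denote positive constants that depend at most on $d$ and
may change from line to line.

\section{Perturbing a shift}\label{secb}

A \emph{box} is a product of $d$ finite intervals of integers. Let $\X$ be a
disjoint union of finitely many boxes, each lying in its own copy of $\Z^d$, and
let $\widehat\X$ be the union of these copies. We write $e_u$ for the standard
basis vectors of $\ell^2(\X)$. For $u\in\widehat\X\setminus\X$ we set $e_u=0$, and
$\xi_u=0$ for all $\xi\in\ell^2(\X)$. The \emph{shift} $S=(S_1,\dots,S_d)$ is defined
by $S_je_u=e_{u+\vare_j}$ for $u\in\X$.

An \emph{edge} is a pair $(u,j)$ with $u\in\widehat\X$; it starts at $u$ and ends at
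$u+\vare_j$. A \emph{path} is a finite sequence of edges, each starting where the
previous one ends. A set of edges has \emph{depth at most} $m$ if no path contains
more than $m$ of them. A \emph{toll} is a function $\delta\ge0$ on the edges whose
sum along every path is at most $1$.

\begin{definition}
For a $d$-tuple $Y$ of operators on $\ell^2(\X)$, we write $|Y|\le\theta$ if there is
a toll $\delta$ such that, for all $j$ and all vectors $\xi,\eta$,
\begin{equation}\label{eqtoll}
|\ip{Y_j\xi}{\eta}|\ \le\ \theta\Big(\sum_u\delta(u,j)|\xi_u|^2\Big)^{1/2}
\Big(\sum_u\delta(u,j)|\eta_{u+\vare_j}|^2\Big)^{1/2}.
\end{equation}
\end{definition}

\begin{lemma}\label{lemtoll}
(a) If $|Y|\le\theta$ and $|Y'|\le\theta'$, then $|Y+Y'|\le\theta+\theta'$.

(b) The condition $|Y|\le\theta$ is preserved under direct sums; under taking
adjoints, if all boxes are reflected by $u\mapsto-u$; and under multiplying all
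boxes by an interval in a new direction, if $Y_j$ is replaced by $Y_j\otimes I$ and
the new component is $0$.

(c) Let $E$ and $E'$ be sets of edges, of depth at most $m$ and $m'$. Suppose that
for each $j$ we have $\|Y_j\|\le\mu$, that $Y_je_u=0$ unless $(u,j)\in E$, and that
the range of $Y_j$ lies in the span of $\{e_{u+\vare_j}:(u,j)\in E'\}$. Then
$|Y|\le2\mu\sqrt{mm'}$.
\end{lemma}

\begin{proof}
For (a), use the toll $(\theta\delta+\theta'\delta')/(\theta+\theta')$ and the
Cauchy--Schwarz inequality. For (b), note that a path stays in one copy of
$\Z^d$, that reflection reverses paths, and that deleting a coordinate takes paths
to paths. For (c), use the toll $1_E/(2m)+1_{E'}/(2m')$.
\end{proof}

\begin{prop}\label{propren}
If $T$ is a commuting tuple on $\ell^2(\X)$ and $|T-S|\le1/5$, then
$\|p(T)\|\le\sqrt2\,\sa p$ for every polynomial $p$.
\end{prop}

\begin{proof}
Let $\delta$ be a toll for $Y=T-S$. Let $\omega(u)$ be $1$ plus the supremum of the
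sums of $\delta$ along paths starting at $u$. Then $1\le\omega\le2$ and
$\omega(u)\ge\omega(u+\vare_j)+\delta(u,j)$. It suffices to show that each $T_j$ is a
contraction on $\ell^2(\X,\omega)$.

Fix $\xi$ and set $D=\sum_u\delta(u,j)|\xi_u|^2$. We have
$\|S_j\xi\|_\omega^2\le\|\xi\|_\omega^2-D$. Taking $\eta=\omega S_j\xi$ in
\eqref{eqtoll} gives $|\ip{Y_j\xi}{S_j\xi}_\omega|\le2D/5$. As $\delta\le1$,
\eqref{eqtoll} also gives $\|Y_j\xi\|_\omega^2\le2D/25$. Therefore
\[
\|T_j\xi\|_\omega^2\ \le\ \|\xi\|_\omega^2-D+\tfrac45D+\tfrac2{25}D\ \le\
\|\xi\|_\omega^2. \qedhere
\]
\end{proof}

\section{Some trigonometric polynomials}\label{secc}

Let $k_1,k_2,k_3$ be positive integers with product $N\ge2$. Set $M=(2N)^3$ and
\[
v_1=(-1,1,1),\qquad v_2=2N(1,-1,1),\qquad v_3=4N^2(1,1,-1).
\]
Suppose $\beta_1,\beta_2,\beta_3$ are integers with $|\beta_l|<2N$, not all zero, and
$\beta_m$ is the last non-zero one. Since $(2N-1)(1+2N)<4N^2$,
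\begin{equation}\label{eqlex}
\text{each coordinate of $\textstyle\sum_l\beta_lv_l$ has the same (non-zero) sign as in
$\beta_mv_m$.}
\end{equation}
Let $\A=\{\sum_l\alpha_lv_l:\alpha_l\in\Z,\ 0\le\alpha_l<k_l\}$. This set has $N$ points,
their coordinates have modulus less than $M/2$, and distinct points differ in
every coordinate.

\begin{lemma}\label{lemchain}
Let $\{i,j,l\}=\{1,2,3\}$. A sequence of distinct points of $\A$, or of $-\A$,
along which coordinates $i$ and $j$ are both non-decreasing has at most $k_l$
terms.
\end{lemma}

\begin{proof}
Only $v_l$ has equal signs in coordinates $i$ and $j$. So by \eqref{eqlex}, any two
terms have different digits $\alpha_l$.
\end{proof}

On $\T^3$, define
\[
H=N^{-1/2}\sum_{\gamma\in\A}z^\gamma,\qquad h=|H|^2/N .
\]
Then $0\le h\le1$. The Fourier coefficients of $h$ lie in $[0,1/N]$ and sum to $1$,
and at most $N^2$ of them are non-zero. The coordinates of the frequencies of $h$
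have modulus less than $M$. As $Nh$ is a product of three Fej\'er kernels in the
monomials $z^{v_l}$, \eqref{eqlex} gives
\begin{equation}\label{eqh}
\int h=\frac1N,\qquad
\int h^2=\frac1{N^2}\prod_{l=1}^3\frac{2k_l^2+1}{3k_l}\ \ge\ \frac1{4N}.
\end{equation}

We shall add up many dilates of $h$. To keep the sum bounded we damp each term
where the others are large, an idea familiar from Jones's solution of the
$\bar\partial$ equation \cite{jones}. The next two lemmas provide the damping factors
and the estimate.

\begin{lemma}\label{lemg}
For $j=1,2,3$ there is a trigonometric polynomial $g_j$ with
$|g_j|\le\exp(2/N-h)$ that has the following properties. Its constant term is $1$,
its other frequencies have positive $j$th coordinate, all coordinates of its
frequencies have modulus less than $NM$, and the moduli of its coefficients sum
to at most $e$.
\end{lemma}

\begin{proof}
Let $u=2\sum_{\gamma_j>0}\hat h(\gamma)z^\gamma$. The only frequency of $h$ with
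$\gamma_j=0$ is $0$, so $\operatorname{Re}u=h-1/N$, and the coefficients of $u$ sum to
at most $1$. Hence $|1-u/N|^2\le\exp(-2\operatorname{Re}u/N+1/N^2)$, and we can
take $g_j=(1-u/N)^N$.
\end{proof}

\begin{lemma}\label{lemtour}
Let $\Sigma$ be a finite set, and suppose that for each pair of distinct elements
exactly one of $\tau\to\s$ and $\s\to\tau$ holds. If $0\le t_\s\le1$ for all $\s$, then
\[
\sum_\s t_\s\exp\Big(2-\sum_{\tau\to\s}t_\tau\Big)\ \le\ C_0,
\]
where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $W_m$ be the sum of the $t_\s$ over those $\s$ with $\sum_{\tau\to\s}t_\tau<m$. Summing
$t_\s t_\tau$ over the pairs in this set gives $(W_m^2-W_m)/2\le mW_m$, so $W_m\le2m+1$.
Take $C_0=\sum_{m\ge1}(2m+1)e^{3-m}$.
\end{proof}

\section{Adding a variable}\label{secd}

To iterate our construction we must remember the shape of two orbits. A
\emph{forward track} is a function on $\N^d$ of the form $s\mapsto\alpha(s)e_{o+s}$, where
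$o\in\widehat\X$ and $|\alpha|\le1$. A \emph{backward track} is defined in the same way, with
$e_{o-s}$ in place of $e_{o+s}$.

\begin{definition}\label{defmodel}
Let $d\ge2$, let $B,P,\rho_1,\rho_2,n_3,\dots,n_d$ be positive integers, and let $\Pi$ be
the box
\[
\Pi=[0,B\rho_1)\times[0,B\rho_2)\times[0,n_3)\times\dots\times[0,n_d).
\]
A \emph{model of type} $(B,P;n_3,\dots,n_d)$ \emph{at scale} $(\rho_1,\rho_2)$ consists of a
commuting $d$-tuple $T$ on some $\ell^2(\X)$, two standard basis vectors $x$ and $y$,
and a polynomial $f$ with $\|f\|_\infty\le1$, such that:
\begin{enumerate}
\item[(i)] $|T-S|\le(1-2^{2-d})/5$.
\item[(ii)] The function $s\mapsto T^sx$ is a sum of $P$ forward tracks, and
$s\mapsto T^{*s}y$ is a sum of $P$ backward tracks. All these tracks vanish off $\Pi$.
In each sum, all tracks but the first vanish whenever both $s_1<\rho_1$ and
$s_2<\rho_2$.
\item[(iii)] If $\hat f(s)\ne0$ or $\ip{T^sx}{y}\ne0$, then $s\in\Pi$, $s_1\ge\rho_1$ and
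$s_2\ge\rho_2$.
\end{enumerate}
The \emph{gain} of the model is $|\ip{f(T)x}{y}|$.
\end{definition}

By Proposition~\ref{propren}, the gain is at most $\sqrt2\,\sa f$.

\begin{example}\label{exbase}
Let $d=2$ and $\X=[0,\rho_1]\times[0,\rho_2]$. Then $T=S$, $x=e_0$, $y=e_{(\rho_1,\rho_2)}$
and $f=z_1^{\rho_1}z_2^{\rho_2}$ form a model with $B=2$, $P=1$ and gain $1$.
\end{example}

Keep $k_l,N,M$ as in Section~\ref{secc}, and set $Q=M^3$. Let $\Sigma\subset\N^3$ be a set
of $N$ points, no two of which agree in two coordinates. Let
$\ell_j=2+\max_{\s\in\Sigma}\s_j$. For $j\ne l$, let $c_{jl}$ be the greatest length of a
sequence in $\Sigma$ along which $\s_j$ is strictly increasing and $\s_l$ is
non-decreasing.

\begin{theorem}\label{thmadd}
Let $d\ge3$. Suppose that at every scale there is a model in the $d-1$ variables
$z_1,z_2,z_4,\dots,z_d$, of type $(B,P;n_4,\dots,n_d)$ and gain at least $\Theta$. Put
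$P_1=P_2=P$, $P_3=1$, and
\[
\Delta=\max_{j\ne l}\ P_l^2\,c_{jl}\,k_l .
\]
Then at every scale there is a model in $d$ variables of type
\[
\big((BQ)^{\max(\ell_1,\ell_2)},\ 3N^3P;\ (2Q)^{\ell_3},n_4,\dots,n_d\big)
\]
whose gain is at least $c\,\Theta N/\Delta$.
\end{theorem}

The proof takes up the rest of this section. Fix the scale $(\rho_1,\rho_2)$, let $\Pi$
be the box of the model we seek, and set
\[
\mu=\frac{2^{2-d}}{120\sqrt\Delta}.
\]

\subsection{The blocks}

Let $\rho_3=1$, $R_1=R_2=BQ$ and $R_3=2Q$. For $\s\in\Sigma$ and $j\le3$, define
\[
r_j(\s)=\rho_jR_j^{\s_j}.
\]
We write $r_j$ when $\s$ is understood. For $\gamma\in\Z^3$, let
$\gamma r=(\gamma_1r_1,\gamma_2r_2,\gamma_3r_3,0,\dots,0)$; an integer $m$ used as a vector means
$(m,m,m)$. Take points $w_\s\in\T^3$, which will be chosen at the very end, and for a
trigonometric polynomial $g$ on $\T^3$ put
\[
g_\s(z)=g(w_{\s,1}z_1^{r_1},w_{\s,2}z_2^{r_2},w_{\s,3}z_3^{r_3}).
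\]

For each $\s$, take a model $(T',x',y',f')$ in $d-1$ variables at scale $(Qr_1,Qr_2)$.
Multiply its boxes by $[0,Qr_3]$ in the third direction, and adjoin the shift in
that direction to $T'\otimes I$. This gives a commuting $d$-tuple $U_\s$. Let
$x_\s=x'\otimes e_0$, $y_\s=y'\otimes e_{Qr_3}$ and $\phi_\s=z_3^{Qr_3}f'$. After multiplying $f'$
by a unimodular constant,
\[
\ip{\phi_\s(U_\s)x_\s}{y_\s}\ge\Theta .
\]
The orbits $U_\s^sx_\s$ and $U_\s^{*s}y_\s$ are sums of $P$ tracks, which vanish unless
$s\in\Pi$ and $s_j<R_jr_j$ for $j\le3$. Moreover,
\begin{equation}\label{eqinner}
\hat\phi_\s(s)\ne0\ \text{ or }\ \ip{U_\s^sx_\s}{y_\s}\ne0
\quad\Longrightarrow\quad Qr_j\le s_j<R_jr_j\quad(j\le3).
\end{equation}
Define
\[
\xi_\s=(z^{Mr}H_\s)(U_\s)\,x_\s,\qquad \eta_\s=(z^{Mr}\overline{H_\s})(U_\s)^*\,y_\s,
\]
and, for polynomials $p$,
\begin{equation}\label{eqm}
m_\s(p)=\ip{p(U_\s)\xi_\s}{\eta_\s}=N\ip{(z^{2Mr}h_\s p)(U_\s)x_\s}{y_\s}.
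\end{equation}
Since $3M<Q/2$, \eqref{eqinner} shows that
\begin{equation}\label{eqsupp}
m_\s(z^s)\ne0\quad\Longrightarrow\quad Qr_j/2<s_j<R_jr_j\quad(j\le3).
\end{equation}
A track passes through $y_\s$ at most once. So there are at most $N^2P$ exponents $s$
with $m_\s(z^s)\ne0$, and $|m_\s(z^s)|\le P$ for each of them.

\subsection{The operators}

Let $\X$ consist of the box $\Pi$, the boxes of all the $U_\s$, and the box $-\Pi$. We
denote the basis vectors of the first box by $e_s$ and those of the last by $e'_{-s}$,
and we take $x=e_0$ and $y=e'_0$. Let
\[
T^0=S\oplus\bigoplus_\s U_\s\oplus S .
\]
Define $\Gamma_\s$, from the first block to block $\s$, and $\Gamma'_\s$, from block $\s$ to
the last block, by
\[
\Gamma_\s e_s=U_\s^s\xi_\s,\qquad(\Gamma'_\s)^*e'_{-s}=U_\s^{*s}\eta_\s .
\]
Both orbits vanish off $\Pi$. So these maps, extended by zero to the other blocks,
commute with $T^0$. Let
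\[
Z_\s=\{s\in\N^d:\ s_j<r_j(\s)\text{ for at least two of }j=1,2,3\}.
\]
Let $J_\s$ be the projection onto the span of the $e_s$ with $s\notin Z_\s$, and $J'_\s$ the
projection onto the span of the $e'_{-s}$ with $s\in Z_\s$. Put
\[
G=\mu\sum_\s\Gamma_\s J_\s,\qquad G'=\mu\sum_\s J'_\s\Gamma'_\s,\qquad W=(I+G')(I+G).
\]
Our tuple is $T=WT^0W^{-1}$, which is evidently commuting.

Let $X_j=GT^0_j-T^0_jG$ and $X'_j=G'T^0_j-T^0_jG'$. Multiplying out the triangular
matrices gives $T_j=T^0_j+X_j+X'_j+G'X_j$. Let $\partial_jZ_\s$ be the set of $s\in Z_\s$ with
$s+\vare_j\notin Z_\s$. As $Z_\s$ is closed under decreasing coordinates,
\begin{equation}\label{eqX}
X_je_s=\mu\sum_{\s:\,s\in\partial_jZ_\s}U_\s^{s+\vare_j}\xi_\s,\qquad
(X'_j)^*e'_{-s}=\mu\sum_{\s:\,s\in\partial_jZ_\s}U_\s^{*(s+\vare_j)}\eta_\s .
\end{equation}
Each matrix entry of $G'X_j$ is a sum of numbers $\mu^2m_\s(z^{s+t+\vare_j})$ with
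$s,t\in Z_\s$. For such $s$ and $t$ there is an $i\le3$ with both $s_i<r_i$ and $t_i<r_i$.
By \eqref{eqsupp}, then, $G'X_j=0$, and
\begin{equation}\label{eqT}
T=T^0+X+X'.
\end{equation}
Formulas \eqref{eqX} and \eqref{eqT} exhibit a symmetry. Passing to adjoints and
reflecting all boxes exchanges the first block with the last, $\xi_\s$ with $\eta_\s$,
$X$ with $X'$, and $\A$ with $-\A$, and leaves the construction otherwise unchanged.

Since $Gx=G'x=0$, we have $T^sx=We_s$, that is,
\begin{equation}\label{eqorbit}
T^sx=e_s+\mu\sum_{\s:\,s\notin Z_\s}U_\s^s\xi_\s
+\mu^2\sum_{\s:\,s\notin Z_\s}\ \sum_{t\in Z_\s}m_\s(z^{s+t})\,e'_{-t}.
\end{equation}
The first term is one track, and the second is a sum of $N^2P$ tracks. The third is a
sum of at most $N^3P$ tracks, one for each $\s$ and each value of $s+t$; here we use
$\mu^2P\le1$. If $s_1<\rho_1$ and $s_2<\rho_2$, then $s$ lies in every $Z_\s$ and only the first
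track remains. Together with the symmetry, this proves (ii) of
Definition~\ref{defmodel}. From \eqref{eqorbit} and \eqref{eqsupp},
\begin{equation}\label{eqcoef}
\ip{p(T)x}{y}=\mu^2\sum_\s m_\s(p),
\end{equation}
which gives the part of (iii) that concerns $T$.

\subsection{The size of the perturbation}

We now prove (i). By Lemma~\ref{lemtoll}(b), $|T^0-S|\le(1-2^{3-d})/5$. In view of
\eqref{eqT}, the symmetry, and the choice of $\mu$, it is enough to establish the
following.

\begin{claim}
$|X|\le12\mu\sqrt\Delta$.
\end{claim}

\begin{proof}
Suppose that $\s$ contributes to $X_je_s$ in \eqref{eqX}. Then $j\le3$, and the other two
indices in $\{1,2,3\}$ can be named $i$ and $l$, in just one way, so that
\begin{equation}\label{eqedge}
s_j+1=r_j(\s),\qquad 0\le s_i<r_i(\s),\qquad r_l(\s)\le s_l<R_lr_l(\s).
\end{equation}
Split $X$ into six parts according to $(j,l)$, and consider one of them. By
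\eqref{eqedge}, $s$ determines $\s_j$ and $\s_l$, and hence $\s$. The image of $e_s$ is
\begin{equation}\label{eqimage}
\mu N^{-1/2}\sum_{\gamma\in\A}w_\s^\gamma\,U_\s^{s+\vare_j+(M+\gamma)r}x_\s .
\end{equation}
Split this part again, keeping in the $t$th piece only the $t$th track of the orbit of
each $x_\s$. If $l=3$, the first two coordinates of the exponents in \eqref{eqimage} are
less than $Qr_1$ and $Qr_2$, and so only the first track occurs. Thus there are $P_l$
pieces in every case.

Let $Y$ be one piece, and let $o_\s$ be the starting point of the track that it uses in
block $\s$. Then $Y_je_s$ has norm at most $\mu$, and is supported on the endpoints of the
edges
\begin{equation}\label{eqout}
\big(o_\s+s+(M+\gamma)r,\ j\big),\qquad\gamma\in\A .
\end{equation}
For fixed $\s$, the number $s_j$ is fixed and $\gamma_j$ determines $\gamma$. So different $s$ have
disjointly supported images, and $\|Y_j\|\le\mu$.

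The edges $(s,j)$ that satisfy \eqref{eqedge} for some $\s$ form a set of depth at most
$c_{jl}$: along a path, $\s_j$ increases strictly and $\s_l$ does not decrease. The edges
\eqref{eqout} form a set of depth at most $k_l$. Indeed, along a path $\s$ is fixed,
$\gamma_j$ increases strictly, and $\gamma_i$ does not decrease, because $0\le s_i<r_i$; so
Lemma~\ref{lemchain} applies. By Lemma~\ref{lemtoll}(c), $|Y|\le2\mu\sqrt{c_{jl}k_l}$.
Adding up the pieces proves the claim.
\end{proof}

\subsection{The polynomial}

Given two distinct points of $\Sigma$, at least one of them, say $\tau$, exceeds the other,
$\s$, in at most one coordinate. Make one such choice for each pair, write $\tau\to\s$, and
pick an index $j(\tau,\s)$ such that $\tau_i\le\s_i$ for all $i\ne j(\tau,\s)$. Define
\[
\psi_\s=h_\s\prod_{\tau\to\s}\big(g_{j(\tau,\s)}\big)_\tau,\qquad
f_\s=z^{-2Mr(\s)}\phi_\s\psi_\s,\qquad f=C_0^{-1}\sum_\s f_\s .
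\]
By Lemmas~\ref{lemg} and \ref{lemtour},
\begin{equation}\label{eqpsi}
\sum_\s|\psi_\s|\le C_0
\end{equation}
on the torus, and so $|f|\le1$ there.

For $j\le3$, the exponent of $z_j$ in any monomial of $f_\s$ has the form
\begin{equation}\label{eqexp}
s_j=b+\sum_{\tau\in\Sigma}\beta_\tau r_j(\tau),\qquad Qr_j(\s)\le b<R_jr_j(\s).
\end{equation}
Here the $\beta_\tau$ are integers with $\sum|\beta_\tau|\le4N^2M\le Q/4$, and $\beta_\tau\ge0$
whenever $\tau_j>\s_j$. The negative terms therefore total at most $Qr_j(\s)/4$ in modulus,
and $r_j(\s)\le s_j<\rho_jR_j^{\ell_j}$. Hence $f$ is an analytic polynomial, and it satisfies
(iii).

Next we show that $m_{\s'}(f_\s)=0$ if $\s'\ne\s$. Choose $j$ with $\s_j\ne\s'_j$. If
$\s_j>\s'_j$, then $s_j\ge R_jr_j(\s')$. If $\s_j<\s'_j$, then $b$ and the terms of
\eqref{eqexp} with $\tau_j\le\s'_j$ add up to a number between $0$ and $Qr_j(\s')/2$, while the
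other terms add up to $0$ or to at least $R_jr_j(\s')$. In each case \eqref{eqsupp} gives
$m_{\s'}(z^s)=0$.

It now follows from \eqref{eqcoef} and \eqref{eqm} that
\[
\ip{f(T)x}{y}=\frac{\mu^2N}{C_0}\sum_\s\ip{(\phi_\s h_\s\psi_\s)(U_\s)x_\s}{y_\s}.
\]
Average this over independent, uniformly distributed $w_\s$. The objects
$U_\s,x_\s,y_\s,\phi_\s$ do not depend on these points, and the average of $h_\s\psi_\s$ is the
constant $\int h^2$, because each $g_j$ has mean $1$. By \eqref{eqh}, some choice of the
$w_\s$ gives gain at least $\mu^2N\Theta/(4C_0)$. This completes the proof of
Theorem~\ref{thmadd}. \hfill$\Box$

\section{The lower bounds}\label{sece}

\begin{proof}[Proof of Theorem~\ref{thma}]
Suppose we have models as in the hypothesis of Theorem~\ref{thmadd}, and let $L\ge2$ be
an integer. Take
\begin{equation}\label{eqsigma}
\begin{gathered}
k_1=k_2=P^2L^2,\qquad k_3=1,\qquad N=P^4L^4,\\
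\Sigma=\{(i,\ N-1-i,\ i\bmod L):0\le i<N\}.
\end{gathered}
\end{equation}
Clearly $c_{12}=c_{21}=1$ and $c_{31},c_{32}\le L$. Consider a sequence along which
$i\bmod L$ does not decrease. If $i$ increases strictly, so does
$\lfloor i/L\rfloor+(i\bmod L)$; if $i$ decreases strictly, so does $\lfloor i/L\rfloor$. Hence
$c_{13},c_{23}\le N/L+L$, and
\[
\Delta\le\max(P^4L^3,\ N/L+L)\le2N/L .
\]
So Theorem~\ref{thmadd} multiplies the lower bound for the gain by $cL$.

Start from Example~\ref{exbase} and take this step repeatedly, with parameters
$2\le L_3\le\dots\le L_d$, renaming the variables as needed. By induction, $P$ and $Q$ are
at most $L_j^C$ in the step that uses $L_j$. So the degree in the variable added at that
step is less than
\[
(2Q)^{L_j+1}\le\exp(CL_j\log L_j),
\]
and this bound is retained in the later steps. We end with a polynomial $f$ that has
$\|f\|_\infty\le1$ and $\sa f\ge cL_3\cdots L_d$.

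Finally, assume as we may that $n_3\le\dots\le n_d$, and let
$L_j=\lfloor c\log n_j/\log\log n_j\rfloor$ with $c$ small enough that the degrees are at most
$n_j$. A variable with $L_j<2$ contributes only a bounded factor to the asserted lower
bound, and we leave it out of the construction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmb}]
Let $k_1=k_2=k_3=K\ge2$, and let $\Sigma$ consist of the $K^3$ points
\[
\big(2Ka_1+K+a_3-a_2,\ \ 2Ka_2+K+a_1-a_3,\ \ 2Ka_3+K+a_2-a_1\big),
\]
where $0\le a_1,a_2,a_3<K$. Note that $a_j=\lfloor\s_j/2K\rfloor$. If $a_j$ and $a_l$ are held fixed
and the third digit changes, then $\s_j$ and $\s_l$ move in opposite directions. It follows
that two coordinates determine $\s$, and that $c_{jl}\le2K$.

Apply Theorem~\ref{thmadd} once, to Example~\ref{exbase}, at scale $(1,1)$. As
$\Delta\le2K^2$, the gain is at least $cK$. As $\ell_j\le2K^2+1$, the total degree is at most
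$\exp(CK^2\log K)$. For large $n$, take $K$ to be a small multiple of
$(\log n/\log\log n)^{1/2}$; for bounded $n$, take $p=1$.
\end{proof}

\begin{question}
Can the iterated logarithms be removed from Theorem~\ref{thma}? Where between $1/2$
and $1$ does the best exponent in Theorem~\ref{thmb} lie?
\end{question}

\section{Interpolating sequences}\label{secf}

In this section we prove Theorem~\ref{thmc}. The \emph{interpolation constant} of a finite
set, for a given norm, is the infimum of those $K$ such that every function of modulus
at most $1$ on the set has a holomorphic extension of norm at most $K$.

We use the construction of Section~\ref{secd} with $d=3$, at scale $(1,1)$, starting from
Example~\ref{exbase}. We take the data \eqref{eqsigma} with $P=1$ and $L$ large, and all
$w_\s=(1,1,1)$. Thus $R_j=2Q$, the tuple $U_\s$ is the shift on $\prod_j[0,Qr_j]$, and
$N\mu^2\ge cL$. Observe that each point of $\Sigma$ exceeds each other point in some
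coordinate.

Let $q=M^2$. For $\s\in\Sigma$, put $a=qr(\s)$ and $V_\s=a_1a_2a_3$, and let
\[
\Lambda_\s=\big\{(e^{-1/a_j}\zeta_j)_{j=1}^3:\ \zeta_j^{a_j}=1,\ h_\s(\zeta)\ge1/8\big\},
\qquad\Lambda=\bigcup_\s\Lambda_\s .
\]
Since $q>2M$, the averages of $h_\s$ and $h_\s^2$ over these roots of unity are the integrals
in \eqref{eqh}. As $h^2\le h/8+1_{\{h\ge1/8\}}$, we get
\begin{equation}\label{eqcount}
|\Lambda_\s|\ge V_\s/(8N).
\end{equation}
In passing from $\zeta$ to the corresponding $\l\in\Lambda_\s$, each monomial of $h_\s$ and of
$z^{Mr}H_\s$ is multiplied by $1+O(1/M)$. So for large $L$,
\begin{equation}\label{eqlarge}
|h_\s(\l)|\ge1/10,\qquad|\l^{Mr}H_\s(\l)|\ge\sqrt N/4\qquad(\l\in\Lambda_\s).
\end{equation}

\begin{lemma}\label{lemhinf}
For large $L$, the interpolation constant of $\Lambda$ for the supremum norm is at most $C$.
\end{lemma}

\begin{proof}
Let $b_\s=z^a\psi_\s$. As in \eqref{eqexp}, and because $4N^2M\le q/2$, this is a polynomial
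divisible by $z^{a/2}$. If $\tau\to\s$ and $j=j(\tau,\s)$, then $\tau_j>\s_j$. So every monomial $z^s$
of $b_\s-z^ah_\s$ has $s_j\ge2Qr_j$ for some $j$. The moduli of the coefficients sum to at most
$e^N$, and therefore $|b_\s-z^ah_\s|\le e^{N-2M}$ on $\Lambda_\s$. By \eqref{eqlarge}, $|b_\s|\ge c$ on
$\Lambda_\s$. On $\Lambda_\tau$ with $\tau\ne\s$ we have instead
\[
|b_\s|\le C_0|z^{a/2}|\le C_0e^{-Q},
\]
by \eqref{eqpsi} and the fact that $\s_j>\tau_j$ for some $j$.

For $\l\in\Lambda_\s$, let
\[
\kappa_\l(z)=\prod_{j=1}^3\Big(\frac1{a_j}\sum_{t=0}^{a_j-1}(z_j/\l_j)^t\Big)^2,\qquad
p_\l=\frac{\kappa_\l b_\s}{b_\s(\l)} .
\]
The function $\kappa_\l$ is $1$ at $\l$ and vanishes on the rest of $\Lambda_\s$. By Parseval's identity
for roots of unity, $\sum_{\l\in\Lambda_\s}|\kappa_\l|\le e^6$ on the closed tridisk. So
$\sum_{\l\in\Lambda}|p_\l|\le C$ on $\T^3$, by \eqref{eqpsi}. Moreover, if $|t_\l|\le1$, then
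$\sum t_\l p_\l$ takes the values $t_\l$ on $\Lambda$ up to an error of at most $CNe^{-Q}\le1/2$.
Iteration removes the error.
\end{proof}

\begin{lemma}\label{lemsa}
For large $L$, the interpolation constant of $\Lambda$ for the Schur--Agler norm is at least
$c\sqrt L$.
\end{lemma}

\begin{proof}
Let $\sa F<\infty$. The tuple $T$ is nilpotent, and the proof of Proposition~\ref{propren}
gives $\|F(T)\|\le\sqrt2\,\sa F$. Fix $\l\in\Lambda_\s$. Let $F^+$ be the part of the Taylor series of
$F$ whose exponents lie outside $Z_\s$, and let $\Phi=z^{Mr}H_\s F^+$, so that
$\|\Phi\|_{H^2}\le\sqrt N\|F\|_{H^2}$. By \eqref{eqorbit}, the component of $F(T)x$ in block $\s$ is $\mu$
times the vector of those coefficients of $\Phi$ whose exponents lie in $\prod_j[0,Qr_j]$.

The sum of $|\l^s|^2$ over $\N^3$ is at most $CV_\s$. The sums over $Z_\s$ and over the complement
of $\prod_j[0,Qr_j]$ are at most $CV_\s/q^2$. By \eqref{eqlarge},
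\[
|F(\l)|\le|(F-F^+)(\l)|+4N^{-1/2}|\Phi(\l)|,
\]
and the Cauchy--Schwarz inequality yields
\begin{equation}\label{eqeval}
\frac N{V_\s}|F(\l)|^2\ \le\ C\Big(\mu^{-2}\|F(T)x\|^2+\frac N{q^2}\|F\|_{H^2}^2\Big).
\end{equation}

We finish with the usual averaging over signs. Suppose that each $\epsilon\in\{\pm1\}^\Lambda$ has an
extension $F_\epsilon$ with $\sa{F_\epsilon}\le K$. Let $F_\l$ be the average of $\epsilon_\l F_\epsilon$. Then $F_\l(\l)=1$,
and by Bessel's inequality
\[
\sum_\l\|F_\l(T)x\|^2\le2K^2,\qquad\sum_\l\|F_\l\|_{H^2}^2\le K^2 .
\]
Apply \eqref{eqeval} to $F_\l$ and sum over $\Lambda$. By \eqref{eqcount} we obtain
$N/8\le CK^2\mu^{-2}$, and so $K^2\ge cL$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmc}]
By the two lemmas there are finite sets $\Lambda^1,\Lambda^2,\dots$ whose interpolation constants are
less than a fixed $K$ for the supremum norm, and tend to infinity for the Schur--Agler
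norm. Neither constant changes when a disk automorphism is applied to the first
coordinate.

Choose distinct points $\zeta_m\in\T$ with disjoint neighborhoods $O_m$ in $\overline\D$, and let
$\theta=1/(4K)$. Let $u_m$ be a power of $(1+\overline{\zeta_m}z_1)/2$ so high that $|u_m|\le2^{-m}\theta$ when
$z_1\notin O_m$. Move $\Lambda^m$ by an automorphism in $z_1$ so that $z_1\in O_m$ and $|u_m-1|\le\theta$ on
$\Lambda^m$. Given data of modulus at most $1$ on $\bigcup_m\Lambda^m$, let $F_m$ interpolate them on $\Lambda^m$,
with $\|F_m\|_\infty\le K$. Then $\sum u_mF_m$ is bounded by $2K$, and matches the data to within
$2K\theta=1/2$. By iteration, the union is an interpolating sequence for $H^\infty(\D^3)$.

The functions of finite Schur--Agler norm form a Banach space. If they interpolated all
bounded data on the union, the open mapping theorem would bound the Schur--Agler
interpolation constants of the sets $\Lambda^m$, contrary to their choice.
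\end{proof}

\begin{remark}\label{remgram}
Let $E$ be the sequence just constructed. Consider all triples $T$ of commuting contractive
matrices that have a basis of joint eigenvectors with distinct joint eigenvalues in $E$. By
the representation theorem of \cite[Section 3]{amoka}, applied to the coordinate functions,
a function $\phi$ on $E$ with $\|\phi(T)\|\le1$ for all such $T$ has an extension to $\D^3$ of
Schur--Agler norm at most $1$. If the Gram matrices of the normalized eigenvectors were
uniformly bounded above and below, this would apply to a fixed multiple of every $\phi$ with
$|\phi|\le1$. So these uniform bounds, which characterize interpolating sequences on the bidisk
\cite{amint}, fail for $E$.
\end{remark}

\end{document}
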